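\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{ThmS}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{Prob}{Problem}
\newtheorem*{Conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rem}[Prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title{Counting periodic points in analytic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold asked for a proof that, in a typical finite-parameter family of maps, the number of periodic points grows at most exponentially for almost every parameter. This fails for generic smooth families, and Berger conjectured that it fails for analytic ones too. We show that in typical real-analytic families the exponential bound holds for \emph{every} parameter.

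Our main theorem concerns an arbitrary analytic family of self-maps of a closed manifold. After almost every perturbation, chosen independently of the parameter, the growth rate of the periodic points of each member is at most its topological entropy. Thus faster growth has infinite codimension. For cubes and tori we also show that the exponential bound holds at every parameter on an open dense set of families, for the compact-open topology on holomorphic representatives.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Synopsis}

In \cite{AM} Artin and Mazur proved that, for a dense set of self-maps of a closed manifold, the number of isolated points of period $n$ is at most exponential in $n$. Smale \cite{Smale} and Bowen \cite{Bowen} asked whether such behaviour is typical, and how the growth rate compares with the topological entropy. Arnold \cite{Arnold} posed the question for finite-parameter families.

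We answer it for real-analytic families, with no exceptional parameters. In a family, degenerate periodic orbits cannot be removed by perturbation. The usual method, which separates periodic points by proving that they are hyperbolic, therefore cannot reach all members. We count them by a degree argument in the complex domain instead. Theorem~\ref{thm:main} treats families that are typical in the sense of measure, and Theorem~\ref{thm:open} treats families that are typical in the sense of category.

\subsection{Growth of periodic points: known and conjectural}

Write $\Fix(f^n)$ for the set of all fixed points of $f^n$, isolated or not.

\begin{Prob}[{\cite[Problems 1992-13 and 1994-47]{Arnold}}]
Show that in a typical finite-parameter family $(f_p)$ of self-maps of a compact manifold, $\#\Fix(f_p^n)$ grows at most exponentially for Lebesgue almost every $p$.
\end{Prob}

In the sense of Baire category, the known answers in dimension at least two are negative. Kaloshin \cite{Kal} found open sets of $C^r$ diffeomorphisms in which the generic map has \emph{fast growth}: it beats any prescribed sequence along a subsequence of periods. For finite $r$, Berger \cite{Ber1} found open sets of $C^r$ families in which the generic family has fast growth at every parameter. He has recently constructed $C^\infty$-generic families with superexponential growth \cite{Ber2}. Asaoka \cite{Asa} had treated smooth area-preserving families. He also proved that fast growth is locally dense among analytic Hamiltonian diffeomorphisms of the $2$-torus, for the inductive limit topology. Partly on this evidence, Berger included the analytic class $r=\omega$ in the following conjecture.

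\begin{Conj}[{\cite[Introduction]{Ber1}}]
For every $r\in\{1,\dots,\infty,\omega\}$ there is an open set of $C^r$ diffeomorphisms such that, for every $k\ge0$, a $C^r$-generic $k$-parameter family in this set has fast growth at every small parameter.
\end{Conj}

The closest positive result is due to Kaloshin and Hunt \cite{KH1,KH2}. For $r>1$, a $C^r$ diffeomorphism that is prevalent in the sense of \cite{HSY} satisfies $\#\Fix(f^n)\le\exp(Cn^{1+\delta})$ for each $\delta>0$. By Fubini's theorem a result of this kind passes to almost every member of a typical family. It gives no information at the bifurcation parameters. For all $C^\infty$ surface diffeomorphisms, Burguet \cite{Bur} bounds by the entropy the growth rate of those saddles whose Lyapunov exponents stay away from zero.

\subsection{Preliminaries}\label{sec:prelim}

Let $M\subset\R^N$ be one of the following.
\begin{itemize}
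\item A closed real-analytic submanifold. Then $T$ denotes an open tubular neighbourhood and $\pi:T\to M$ the nearest-point projection.
\item A closed $N$-dimensional cube. Then $T$ denotes its interior and $\pi:T\to M$ the inclusion.
\end{itemize}
By the Morrey--Grauert theorem, the first case covers all closed analytic manifolds.

A subset of $\C^N$ is \emph{symmetric} if it is invariant under complex conjugation. A holomorphic map is \emph{real} if it commutes with conjugation. Let $W\subset\C^N$ be a symmetric open set containing $M$. We call a real holomorphic map $F:W\to\C^N$ \emph{admissible} if $F(M)\subset T$. It then represents the analytic map
\[
f_F:=\pi\circ F|_M:M\to M.
\]
Every analytic family $(f_p)$ of self-maps of a closed manifold, with $p$ in a closed ball, arises in this way: take $F_p=f_p\circ\pi$ and $W$ small.

The \emph{real coordinates} of $z\in\C^N$ are the real and imaginary parts of its entries. We write $\|z\|$ for the largest of their absolute values.

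If $W$ is bounded, let $\cA$ be the real Banach space of bounded real holomorphic maps $W\to\C^N$, with the supremum norm. Fix $R\ge1$ with $W\subset\{|z_i|<R/2\text{ for all }i\}$, and fix any $\kappa>0$. Let $\mu$ be the law of the random series
\begin{equation}\label{eq:omega}
\omega(z)=\kappa\sum_{\alpha\in\Z_{\ge0}^N}\xi_\alpha\,(z/R)^\alpha,
\end{equation}
where the $\xi_\alpha$ are independent and uniformly distributed in $[-1,1]^N$. The support of $\mu$ is a compact subset of the ball of radius $2^N\kappa$ in $\cA$.

We call a compact set $\cF\subset\cA$ \emph{finite-dimensional} if its upper box dimension is finite. A $k$-parameter family over a closed ball, depending analytically or just H\"older continuously on the parameter, is finite-dimensional.

\subsection{Main results on typical families}

\begin{Thm}[see Theorem~\ref{thm:precise} for a local form]\label{thm:main}
Let $W$ be bounded and let $\cF\subset\cA$ be compact and finite-dimensional. For $\mu$-almost every $\omega$ the following holds. For \emph{every} admissible $F\in\cF+\omega$, all the sets $\Fix(f_F^n)$ are finite and
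\begin{equation}\label{eq:bowen}
\limsup_{n\to\infty}\frac1n\log\#\Fix(f_F^n)\le\htop(f_F).
\end{equation}
Moreover, on each compact set of admissible members of $\cF+\omega$ there is a single constant $C$ with $\#\Fix(f_F^n)\le C^n$ for all $n\ge1$.
\end{Thm}

So almost every translate of any finite-dimensional set misses the set of maps violating \eqref{eq:bowen}. This is the sense in which that set has infinite codimension. Katok \cite{Kat} proved the reverse of \eqref{eq:bowen} for all $C^{1+\alpha}$ diffeomorphisms of closed surfaces, which gives the following.

\begin{Cor}
Let $M$ be a closed surface. For almost every $\omega$, equality holds in \eqref{eq:bowen} for every admissible $F\in\cF+\omega$ such that $f_F$ is a diffeomorphism.
\end{Cor}

For the topological statement we consider two types of pairs $(M,W)$.
\begin{enumerate}
\item[(a)] $M=[-1,1]^N$ and $W=\Omega^N$, where $\Omega\subseteq\C$ is a symmetric simply connected domain containing $[-1,1]$.
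\item[(b)] $M=(S^1)^d\subset(\R^2)^d$ and $W=\{|x_i\pm\sqrt{-1}\,y_i|<R_0\text{ for all }i\}$, where $1<R_0\le\infty$.
\end{enumerate}
Let $B\subset\R^k$ be compact, with $k\ge0$, and let $P\subset\C^k$ be a symmetric open neighbourhood of $B$. The real holomorphic maps $P\times W\to\C^N$ form a Fr\'echet space for the compact-open topology. Let $\mathcal U$ be the open set of those $F$ for which $F_p=F(p,\cdot)$ is admissible for all $p\in B$.

\begin{Thm}\label{thm:open}
In cases \textup{(a)} and \textup{(b)}, every family $F$ in an open dense subset of $\mathcal U$ has a constant $C$ such that
\[
\#\Fix(f_{F_p}^n)\le C^n\qquad\text{for all }p\in B\text{ and all }n\ge1.
\]
\end{Thm}

\begin{Rem}
Families of diffeomorphisms of the torus form an open subset of $\mathcal U$. Hence, for this Baire topology, Arnold's problem has a positive answer and the analytic case of Berger's conjecture is false on tori of every dimension. The choice of topology matters. The inductive limit topology is not Baire \cite{Asa}, so genericity has little meaning there. We do not decide the conjecture for the norm topology of $\cA$, nor on other closed manifolds. In those settings we prove only the measure-theoretic statement, Theorem~\ref{thm:main}.
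\end{Rem}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}

Suppose that $\cF$ has dimension less than $k$. We draw $k+1$ fine grids of real hyperplanes in $\C^N$, and consider complex orbits of length $n$ that close up with error at most $\eta$. For such an approximate cycle, touching a grid is one condition more than it has degrees of freedom. Touching all the grids costs $k+1$ conditions. So almost surely each member of the family has a grid that none of its approximate cycles touches.

To make this count valid, the points of the cycles must be well separated. We arrange this by merging nearby cycles. Because cycles are permuted by an abelian group of order $2n$, only $O(\log n)$ mergers are needed. As a result we can take $\log(1/\eta)=\exp(O(\log^2n))$.

On the cells of an untouched grid, Rouch\'e's theorem lets us replace $\sqrt n$ iterates at a time by Taylor polynomials of degree about $\log(1/\eta)$. B\'ezout's theorem then allows only $e^{o(n)}$ periodic points for each itinerary through the cells, however degenerate they are. Yomdin's theory bounds the number of itineraries in terms of the entropy.

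Several ingredients come from earlier work. Enumerating lattice pseudo-orbits, and estimating the probability of each by polynomial interpolation, is the method of Kaloshin and Hunt \cite{KH1,KH2}. Playing the number of conditions against a box dimension is as in \cite{SYC}. The use of B\'ezout's theorem goes back to \cite{AM}, and the use of Taylor polynomials of iterates to Yomdin \cite{Yom1,Yom2}. The qualitative principle that non-isolated solutions have infinite codimension is Tougeron's \cite{Tou}.

\section{Examples}

\subsection{A circle family}

Consider $f_p(x)=x+p+\frac1{10}\sin2\pi x$ on $\R/\Z$, for $0\le p\le\frac12$. Every nearby family has a fixed point at $p=0$ and none at $p=\frac12$. If no fixed point had multiplier $1$, their number would not depend on $p$. So every nearby family has a member with a degenerate fixed point, and Theorem~\ref{thm:main} cannot follow from a lower bound on hyperbolicity.

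\subsection{All polynomial maps}

The real polynomial maps form a countable union of compact finite-dimensional subsets of $\cA$. Hence, for almost every $\omega$, inequality \eqref{eq:bowen} holds for all admissible maps $Q+\omega$ with $Q$ a real polynomial map of any degree. By choosing $Q$ we can prescribe arbitrary finite jets of $Q+\omega$ at finitely many real points.

\subsection{An infinite-dimensional family}

Compactness alone is not enough in Theorem~\ref{thm:main}. Let $F_0$ represent the identity of a closed manifold of positive dimension, and let $\cF=F_0-\operatorname{supp}\mu$. Then $\cF$ is compact, and $\cF+\omega$ contains $F_0$ for almost every $\omega$.

\section{Proof of Theorem~\ref{thm:open}}

Here and in Section~\ref{sec:count} we use the following classical facts. The first is Rouch\'e's theorem in several variables, which follows from the homotopy invariance of the degree. The second is B\'ezout's inequality \cite[\S12.3]{Ful}.

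\begin{Lem}\label{lem:rouche}
\textup{(1)} Let $U\subset\C^\nu$ be bounded and open. Let $\Psi,\Psi_0$ be holomorphic maps from a neighbourhood of $\overline U$ to $\C^\nu$. Suppose that, in some norm, $\Psi-\Psi_0$ is strictly smaller than $\Psi_0$ at each point of $\partial U$. Then $\Psi$ and $\Psi_0$ have the same finite number of zeros in $U$, counted with their positive multiplicities.

\textup{(2)} A polynomial map $\C^\nu\to\C^\nu$ of degree at most $D$ has at most $D^\nu$ isolated zeros, counted with multiplicity.
\end{Lem}

The idea is to add a term that is small on a given compact set and dominant further out. In case (a) the resulting maps are polynomial-like, and their periodic points are counted as in \cite{DS}.

Let $F\in\mathcal U$, and let $X\subset P\times W$ be a compact set containing $B\times M$. We construct real holomorphic maps $E_D:W\to\C^N$ that tend to $0$ uniformly on the projection of $X$ as $D\to\infty$. For large $D$, we show that $F+E_D$ has a neighbourhood on which the required bound holds. This proves the theorem.

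\smallskip\noindent\emph{Case} (a). Let $\phi$ be a real biholomorphism of $\Omega$ onto the unit disc or onto $\C$. Choose $0<r<r'$ such that the projection of $X$ lies in $\{|\phi|<r\}^N$, and $\Delta:=\{|\phi|<r'\}^N$ is relatively compact in $W$. Put
\[
E_D(z)=\bigl((\phi(z_i)/r)^D\bigr)_{i=1}^N .
\]
Consider the following open condition on $F'\in\mathcal U$:
\begin{equation}\label{eq:open}
\sup_{p\in B}\ \sup_{z,w\in\overline\Delta}\ \max_i\,\bigl|(F'_p(z)-E_D(z)-w)_i\bigr|<(r'/r)^D.
\end{equation}
It holds for $F'=F+E_D$ when $D$ is large, since the left side is then independent of $D$. Assume \eqref{eq:open}, and define maps on $\overline\Delta^{\,n}$ by
\[
\Psi=\bigl(F'_p(z^j)-z^{j+1}\bigr)_{j\in\Z/n},\qquad \Psi_0=\bigl(E_D(z^j)\bigr)_{j\in\Z/n}.
\]
At each boundary point some component of $\Psi_0$ has modulus $(r'/r)^D$. By Lemma~\ref{lem:rouche}, $\Psi$ has $D^{Nn}$ zeros in $\Delta^n$, counted with multiplicity. Distinct points of $\Fix(f_{F'_p}^n)$ give distinct zeros.

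\smallskip\noindent\emph{Case} (b). Use the coordinates $z_i^\pm=x_i\pm\sqrt{-1}\,y_i$, and write $F_i^\pm$ for the corresponding components of a map. We parametrize the complexified torus by $z\in(\C^*)^d$, setting $z_i^\pm=z_i^{\pm1}$. If $z\in M$ and $w=f_{F'_p}(z)$, then $w_i$ is the unit complex number in the direction of $(F'_p)_i^+(z)$. Therefore
\begin{equation}\label{eq:torus}
w_i^{-1}(F'_p)_i^+(z)-w_i\,(F'_p)_i^-(z)=0\qquad(1\le i\le d).
\end{equation}
Choose $1<r<r'<R_0$ such that all $|z_i^\pm|<r$ on the projection of $X$. Define the real polynomial map $E_D$ by $(E_D)_i^\pm=(z_i^\pm/r)^D$, and put $\Delta=\{1/r'<|z_i|<r'\text{ for all }i\}$.

Let $\Psi$ be the map on $\overline\Delta^{\,n}$ formed by the left sides of \eqref{eq:torus} with $(z,w)=(z^j,z^{j+1})$, $j\in\Z/n$. Let $\Psi_0$ be the same map with $E_D$ in place of $F'_p$. At each boundary point, some component of $\Psi_0$ has modulus at least
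\[
\beta_D=r^{-D}\bigl((r')^{D-1}-(r')^{1-D}\bigr),
\]
and $\beta_D\to\infty$. So Lemma~\ref{lem:rouche} applies under the open condition
\[
2r'\sup_{B\times\overline\Delta}\ \max_{i,\pm}\,|(F'-E_D)_i^\pm|<\beta_D,
\]
which $F+E_D$ satisfies for large $D$. Up to nonvanishing factors, the components of $\Psi_0$ are $(z_i^j)^{2D}-(z_i^{j+1})^2$. Hence $\#\Fix(f_{F'_p}^n)\le(2D)^{dn}$. \qed

\section{Grids Avoided by Approximate Cycles}

\subsection{Definitions}\label{sec:defs}

From now on $W$ is bounded and $\cF$ is as in Theorem~\ref{thm:main}. Fix an integer $k\ge1$ such that, for all small $u>0$, the set $\cF$ contains a $u$-net $\cF_u$ with at most $u^{-k}$ elements. Fix also a nonempty compact set $T_0\subset T$, and let $V_r$ be its open $r$-neighbourhood in $\C^N$.

Choose $\rho\in(0,1)$ so that $\pi$ extends to a real holomorphic map from $V_{3\rho}$ into a compact set $W_0$ with $M\subset W_0\subset W$. For $F\in\cF+\operatorname{supp}\mu$ put
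\[
G:=F\circ\pi:V_{3\rho}\to\C^N.
\]
These maps are uniformly bounded. By the Cauchy estimates there is $L\ge2$, independent of $F$, such that $F$ is $L$-Lipschitz on $W_0$, and $\pi$ and $G$ are $L$-Lipschitz on $V_{2\rho}$.

Implied constants, and the meaning of ``$n$ large'', may depend on these fixed data and on $\mu$. They do not depend on $F$ or $\omega$.

\subsection{Choice of parameters}

Put $J=k+1$. For each large $n$ set
\[
K=n^3,\qquad \ell=\lceil J(2+\log_2n)\rceil,\qquad A=n^2K^\ell,\qquad \eta=e^{-A},\qquad \tau=e^{-n^{2/3}}.
\]
Note that
\begin{equation}\label{eq:logA}
\log A=O(\log^2n).
\end{equation}
For $1\le a\le J$ define
\[
\Lambda_a=\Bigl\{x\in\R:\ \operatorname{dist}(x,\tau\Z)=\frac{a\tau}{2J+2}\Bigr\}.
\]
Each $\Lambda_a$ is invariant under $x\mapsto-x$, and has two points in every half-open interval of length $\tau$. The sets $\{0\},\Lambda_1,\dots,\Lambda_J$ are at mutual distance at least $\tau/(2J+2)$.

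\begin{Def}
An \emph{$\eta$-cycle} of $F$ is a sequence $Y=(Y_j)_{j\in\Z/n}$ in $V_\rho$ such that $\|G(Y_j)-Y_{j+1}\|\le\eta$ for all $j$. It \emph{touches} $\Lambda_a$ if some real coordinate of some $Y_j$ lies in $\Lambda_a$.
\end{Def}

\subsection{Statement of the proposition}

\begin{Prop}\label{prop:grid}
For $\mu$-almost every $\omega$ there is $n_0$ with the following property. For every $n\ge n_0$ and every $F\in\cF+\omega$, there is $a\in\{1,\dots,J\}$ such that no $\eta$-cycle of $F$ touches $\Lambda_a$.
\end{Prop}

\subsection{Auxiliary results}

A set is \emph{$\delta$-separated} if its distinct elements are at distance at least $\delta$. The first lemma is proved in the appendix.

\begin{Lem}\label{lem:smallball}
There is $C=C(N,R,\kappa)$ with the following property. Let $X\subset W$ be a symmetric $\delta$-separated set of $q\ge1$ points, where $0<\delta\le1$. For all $v>0$ and all vectors $c_x\in\C^N$,
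\[
\mu\bigl\{\omega:\ \|\omega(x)-c_x\|\le v\text{ for all }x\in X\bigr\}\le v^{Nq}(C/\delta)^{Nq^2}.
\]
\end{Lem}

The second lemma provides the separation. It uses only logarithmically many scales, which is what makes \eqref{eq:logA} possible.

\begin{Lem}\label{lem:gap}
Let a finite abelian group $H$ act by linear isometries on a real normed space, and let $Y^1,\dots,Y^J$ be vectors in it. Let $\ell\ge J(1+\log_2|H|)$ be an integer, and let $s_0,\dots,s_\ell>0$ satisfy $s_{t-1}\le s_t/2$. Then there are $t\in\{1,\dots,\ell\}$ and vectors $Z^1,\dots,Z^J$ such that
\[
\|Z^a-Y^a\|\le2|H|s_{t-1}\qquad(1\le a\le J)
\]
and the set $\cZ=\bigcup_aHZ^a$ is $s_t$-separated.
\end{Lem}

\begin{proof}
Start with $Z^a=Y^a$. Let $\Phi$ be the sum of $1+\log_2|O|$ over the distinct $H$-orbits $O\subset\cZ$. We always have $1\le\Phi\le\ell$.

At stage $t=1,2,\dots$ we stop if $\cZ$ is $s_t$-separated. Otherwise we take $Z\ne Z'$ in $\cZ$ with $\|Z-Z'\|<s_t$, and define a vector $Z^*$ as follows.
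\begin{itemize}
\item If $Z'\notin HZ$, let $Z^*=Z'$.
\item If $Z'=hZ$, let $Z^*$ be the average of $Z$ over the cyclic group generated by $h$. Since $\|h^iZ-Z\|\le is_t$, we have $\|Z^*-Z\|\le|H|s_t$. The vector $Z^*$ is fixed by $h$. As $H$ is abelian, it is also fixed by the stabilizer of $Z$, which does not contain $h$. Thus $|HZ^*|\le|HZ|/2$.
\end{itemize}
For each $a$ with $Z^a\in HZ$, choose $g\in H$ with $Z^a=gZ$, and replace $Z^a$ by $gZ^*$. This removes the orbit $HZ$ from $\cZ$. It adds either no new orbit or one of at most half the size. So $\Phi$ drops by at least $1$, while each $Z^a$ moves by at most $|H|s_t$.

The process therefore stops at some stage $t\le\ell$. The total displacement is at most $|H|(s_1+\dots+s_{t-1})\le2|H|s_{t-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:grid}}

Put $s_t=\exp(-AK^{-t})$ for $0\le t\le\ell$. Then $s_0=\eta$, $s_{t-1}=s_t^K$ and $s_t\le e^{-n^2}$. Given $t\ge1$, we abbreviate
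\[
s=s_t,\qquad u=s^{K-1}.
\]
Throughout the proof $n$ is large, so any quantity of size $e^{O(n)}$ is smaller than $1/s$.

A \emph{pattern of level $t$} is a triple $(S,\sigma,F_1)$ with the following properties.
\begin{enumerate}
\item[(i)] $S\subset V_{2\rho}$ is a symmetric set of at most $2nJ$ points, all of whose real coordinates lie in $u\Z$. The map $\sigma$ is a permutation of $S$, and $F_1\in\cF_u$.
\item[(ii)] $\|\pi(y)-\pi(y')\|\ge s^3$ for distinct $y,y'\in S$.
\item[(iii)] For each $a\le J$, some real coordinate of some point of $S$ is within $2u$ of $\Lambda_a$.
\end{enumerate}
The set of patterns is finite and does not depend on $\omega$. We say that $\omega$ \emph{realizes} the pattern if
\begin{equation}\label{eq:realize}
\|F_1(\pi(y))+\omega(\pi(y))-\sigma(y)\|\le(L+3)u\qquad\text{for all }y\in S.
\end{equation}

\smallskip\noindent\emph{Step 1: if the conclusion fails for $n$ and $\omega\in\operatorname{supp}\mu$, then $\omega$ realizes a pattern.}
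Suppose that $F=F_0+\omega$, with $F_0\in\cF$, has $\eta$-cycles $Y^1,\dots,Y^J$ touching $\Lambda_1,\dots,\Lambda_J$ respectively. The group $H=\Z/n\times\Z/2$ acts on $(\C^N)^{\Z/n}$ by shifts and conjugation, preserving the maximum norm. Lemma~\ref{lem:gap} gives a level $t$ and sequences $Z^a$ such that $\|Z^a-Y^a\|\le4ns^K\le u$ and $\cZ=\bigcup_aHZ^a$ is $s$-separated.

Since $G$ is real, $H$ preserves the set of $\eta$-cycles. Hence every $Z\in\cZ$ is within $4ns^K$ of an $\eta$-cycle. Its entries lie in $V_{\rho+u}$, and
\begin{equation}\label{eq:defect}
\|G(Z_j)-Z_{j+1}\|\le\eta+4n(L+1)s^K\le u .
\end{equation}

We claim that
\begin{equation}\label{eq:sep}
\|\pi(Z_0)-\pi(Z'_0)\|\ge s^2\qquad\text{for distinct }Z,Z'\in\cZ.
\end{equation}
If not, \eqref{eq:defect} gives $\|Z_1-Z_1'\|\le Ls^2+2u\le2Ls^2$. It also gives
\[
\|Z_{j+1}-Z'_{j+1}\|\le L\|Z_j-Z'_j\|+2u.
\]
By induction $\|Z_j-Z'_j\|\le(2L)^js^2<s$ for $1\le j\le n$. This contradicts the separation of $\cZ$.

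By \eqref{eq:sep}, the map $Z\mapsto Z_0$ is a bijection of $\cZ$ onto a symmetric set $S'$ of at most $2nJ$ points. This set contains every entry of every $Z^a$. The rule $Z_0\mapsto Z_1$ defines a permutation of $S'$.

Round each real coordinate of each point of $S'$ towards zero to a multiple of $u$. This operation commutes with conjugation and moves points by at most $u$. Since $s^2-2Lu\ge s^3$, it is injective on $S'$, and its image $S$ satisfies (ii). Property (iii) holds because $Y^a$ touches $\Lambda_a$. Transport the permutation to $S$, and choose $F_1\in\cF_u$ within $u$ of $F_0$. The error in \eqref{eq:defect} increases by at most $(L+1)u$ through rounding, and by at most $u$ through the change from $F_0$ to $F_1$. This proves \eqref{eq:realize}.

\smallskip\noindent\emph{Step 2: the number of patterns.}
Fix $t$ and $q=\#S\le2nJ$. To specify $S$, we give the number of its real points, and then list the real points and one point from each conjugate pair. This takes exactly $Nq$ real numbers, each a bounded multiple of $u$.

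The sets $\{0\},\Lambda_1,\dots,\Lambda_J$ are invariant under change of sign, and are more than $4u$ apart. So (iii) forces $J$ \emph{different} entries of the list to lie within $2u$ of $\Lambda_1,\dots,\Lambda_J$ respectively. There are at most $(Nq)^J$ choices for their positions. Each of these entries has $O(1/\tau)$ possible values, and each remaining entry has $O(1/u)$. There are $q!$ choices of $\sigma$ and at most $u^{-k}$ choices of $F_1$. As $J=k+1$, the number of patterns is at most
\begin{equation}\label{eq:patterns}
e^{O(n\log n)}\,u^{-(Nq-J)}\,u^{-k}=e^{O(n\log n)}\,u^{1-Nq}.
\end{equation}

\smallskip\noindent\emph{Step 3: the probability.}
Apply Lemma~\ref{lem:smallball} to the symmetric set $X=\pi(S)$, with $\delta=s^3$. A given pattern is realized with probability at most
\[
\bigl((L+3)u\bigr)^{Nq}(C/s^3)^{Nq^2}\le u^{Nq}s^{-4Nq^2}.
\]
By \eqref{eq:patterns}, the probability that some pattern with the given $t$ and $q$ is realized is at most
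\[
e^{O(n\log n)}\,s^{K-1-16NJ^2n^2}.
\]
Since $K=n^3$, the exponent of $s$ is at least $1$. Summing over $t\le\ell$ and $q\le2nJ$ gives a probability of at most $e^{O(n\log n)-n^2}$. This is summable in $n$. The Borel--Cantelli lemma and Step~1 complete the proof. \qed

\section{Counting Periodic Points Along an Itinerary}\label{sec:count}

\subsection{Statement of the proposition}

For a map $f:M\to M$ put
\[
d_n(x,x')=\max_{0\le j<n}\|f^j(x)-f^j(x')\|.
\]
The next statement is deterministic.

\begin{Prop}\label{prop:count}
Let $n$ be large. Let $F\in\cF+\operatorname{supp}\mu$ satisfy $F(M)\subset T_0$, and put $f=f_F$. Suppose that, for some $a$, no $\eta$-cycle of $F$ touches $\Lambda_a$. Then every subset of $M$ of $d_n$-diameter at most $\tau$ contains at most $e^{n^{2/3}}$ points of $\Fix(f^n)$.
\end{Prop}

\subsection{Proof of Proposition~\ref{prop:count}}

For $x\in\Fix(f^n)$ put $y_j=F(f^j(x))\in T_0$. Then $\pi(y_j)=f^{j+1}(x)$, so $G(y_j)=y_{j+1}$ and $(y_j)$ is an $\eta$-cycle. The point $y_0$ determines $x$, because $x=f^{n-1}(\pi(y_0))$.

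We call the connected components of $(\R\setminus\Lambda_a)^{2N}\subset\C^N$ \emph{cells}. They are open boxes of diameter at most $\tau$. By hypothesis every $y_j$ lies in a cell. Put $m=\lceil\sqrt n\,\rceil$, and choose integers
\[
0=n_0<n_1<\dots<n_b=n,\qquad n_{i+1}-n_i\le m,\qquad b\le m.
\]
The \emph{itinerary} of $x$ is the sequence of cells $Q_i\ni y_{n_i}$, for $0\le i<b$.

\smallskip\noindent\emph{Step 1: at most $D^{Nb}$ points share an itinerary, where $D=\lceil2A\rceil$.}
Fix one point with the given itinerary, and let $(y_j)$ be its cycle. Suppose that $\|z-y_{n_i}\|<\rho L^{-m}$. By induction on $j\le m$, the iterate $G^j(z)$ is defined and
\[
\|G^j(z)-y_{n_i+j}\|<\rho L^{j-m}.
\]
In particular $G^j(z)\in V_\rho$. Thus $G_i:=G^{n_{i+1}-n_i}$ is holomorphic and $O(1)$ on this ball.

For large $n$ we have $4\tau<\rho L^{-m}$. So for $z\in\overline{Q_i}$, the function
\[
\lambda\mapsto G_i\bigl(y_{n_i}+\lambda(z-y_{n_i})\bigr)
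\]
is holomorphic and $O(1)$ on $|\lambda|\le2$. By the Cauchy estimates, the Taylor polynomial $P_i$ of degree $D$ of $G_i$ at $y_{n_i}$ satisfies
\begin{equation}\label{eq:taylor}
\|G_i-P_i\|=O(2^{-D})<\eta\qquad\text{on }\overline{Q_i}.
\end{equation}

On the closure of $U=Q_0\times\dots\times Q_{b-1}\subset\C^{Nb}$ consider
\[
\Psi_0=\bigl(G_i(z^i)-z^{i+1}\bigr)_{i\in\Z/b},\qquad \Psi=\bigl(P_i(z^i)-z^{i+1}\bigr)_{i\in\Z/b}.
\]
We claim that $\|\Psi_0\|>\eta$ on $\partial U$. Suppose that $\|\Psi_0\|\le\eta$ at a point $(z^i)$ of $\overline U$. Then
\[
Y_{n_i+j}=G^j(z^i)\qquad(0\le j<n_{i+1}-n_i)
\]
defines an $\eta$-cycle. If the point lay on $\partial U$, some $z^i$ would lie on $\partial Q_i$, and this cycle would touch $\Lambda_a$. This proves the claim.

By \eqref{eq:taylor} and Lemma~\ref{lem:rouche}, the maps $\Psi_0$ and $\Psi$ have the same finite number of zeros in $U$, with multiplicity. This number is at most $D^{Nb}$. Distinct periodic points with the given itinerary give distinct zeros of $\Psi_0$.

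\smallskip\noindent\emph{Step 2: the number of itineraries.}
Let $x$ range over the points of $\Fix(f^n)$ in a set of $d_n$-diameter at most $\tau$. Each $y_{n_i}$ then ranges over a set of diameter at most $L\tau$, which meets $O(1)$ cells. So there are $e^{O(b)}$ itineraries. By Step~1 and \eqref{eq:logA}, the number of points is at most
\[
e^{O(b)}D^{Nb}=\exp\bigl(O(\sqrt n\,\log^2n)\bigr)\le e^{n^{2/3}}.
\]
This proves the proposition. \qed

\section{The Main Theorem}

\subsection{Statement of the main theorem}

Let $B_n(x,\varepsilon)$ be the open ball of radius $\varepsilon$ about $x$ for the metric $d_n$.

\begin{ThmS}\label{thm:precise}
Let $\cF\subset\cA$ be compact and finite-dimensional, and let $T_0\subset T$ be compact. For $\mu$-almost every $\omega$ there is a constant $C$ such that the following holds for every $F\in\cF+\omega$ with $F(M)\subset T_0$. Write $f=f_F$.
\begin{enumerate}
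\item $\#\Fix(f^n)\le C^n$ for all $n\ge1$.
\item For every $\gamma>0$ there is $\varepsilon>0$ such that, for all sufficiently large $n$,
\[
\sup_{x\in M}\#\bigl(\Fix(f^n)\cap B_n(x,\varepsilon)\bigr)\le e^{\gamma n}.
\]
\item Inequality \eqref{eq:bowen} holds.
\end{enumerate}
\end{ThmS}

\subsection{Relevant theorems from other works}

We need Yomdin's reparametrization theorem for dynamical balls \cite{Yom2,Gro}, in the form that underlies the asymptotic entropy expansiveness of smooth maps \cite{Buz}.

\begin{ThmS}[Yomdin]\label{thm:yomdin}
Let $f$ be a $C^\infty$ self-map of a closed Riemannian manifold $M$ of dimension $d$, and let $\gamma>0$. There are $\varepsilon,C_1>0$ with the following property. For all $n\ge1$ and $x\in M$, the set
\[
\{x':\ \operatorname{dist}(f^j(x),f^j(x'))<\varepsilon\text{ for }0\le j<n\}
\]
is covered by the images of at most $C_1e^{\gamma n}$ maps $\psi:[0,1]^d\to M$, each such that $f^j\circ\psi$ is $1$-Lipschitz for $0\le j<n$.
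\end{ThmS}

On a closed submanifold the Riemannian distance is comparable to the distance given by $\|\cdot\|$, so the theorem applies to the balls $B_n(x,\varepsilon)$. When $M$ is a cube, we place it in a large flat torus. We use a cutoff function to extend $f$ to a smooth self-map of the torus, and apply the theorem there.

\subsection{Proving the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
By Propositions~\ref{prop:grid} and~\ref{prop:count}, for almost every $\omega$ there is an integer $n_*$ such that the following holds for all $n\ge n_*$ and all $F$ under consideration:
\begin{equation}\label{eq:key}
\#\bigl(E\cap\Fix(f^n)\bigr)\le e^{n^{2/3}}\quad\text{if $E\subset M$ has $d_n$-diameter at most }\tau=e^{-n^{2/3}}.
\end{equation}

(1) The map $f=\pi\circ F$ is $L^2$-Lipschitz on $M$. So $M$ is covered by $O\bigl((L^{2n}/\tau)^N\bigr)$ sets of $d_n$-diameter at most $\tau$. By \eqref{eq:key}, $\#\Fix(f^n)\le C_0^n$ for $n\ge n_*$, with $C_0$ independent of $F$. For arbitrary $n$ we have $\Fix(f^n)\subset\Fix(f^{nn_*})$, so we may take $C=C_0^{n_*}$.

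(2) Apply Theorem~\ref{thm:yomdin} with $\gamma/2$ in place of $\gamma$. Divide each parameter cube into $O(\tau^{-d})$ cubes of diameter at most $\tau$. This covers $B_n(x,\varepsilon)$ by $O(C_1e^{\gamma n/2}\tau^{-d})$ sets of $d_n$-diameter at most $\tau$. By \eqref{eq:key}, the ball contains
\[
O\bigl(C_1\exp(\gamma n/2+(d+1)n^{2/3})\bigr)
\]
points of $\Fix(f^n)$. For large $n$ this is at most $e^{\gamma n}$.

(3) Let $r_n(\varepsilon)$ be the least number of balls $B_n(x,\varepsilon)$ that cover $M$. By the definition of entropy, $\limsup\frac1n\log r_n(\varepsilon)\le\htop(f)$. Together with (2), this bounds the left side of \eqref{eq:bowen} by $\htop(f)+\gamma$. Now let $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:precise} to an increasing sequence of compact sets $T_0$ whose interiors cover $T$, and discard the countably many null sets. If $F$ ranges over a compact set of admissible maps, the union of the sets $F(M)$ is a compact subset of $T$. It therefore lies in one of these $T_0$.
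\end{proof}

\section{Appendix: Proof of Lemma~\ref{lem:smallball}}

The $N$ components of $\omega$ are independent. It therefore suffices to prove the bound $v^q(C/\delta)^{q^2}$ for one component, so we take the $\xi_\alpha$ in \eqref{eq:omega} to be scalars.

To a real vector $(\xi_\alpha)_{|\alpha|<q}$ associate the polynomial $\sum\xi_\alpha(z/R)^\alpha$. Record its values at the real points of $X$, and the real and imaginary parts of its values at one point of each conjugate pair. This defines a real matrix $E$ with $q$ rows and at most $q^N$ columns. We first construct a right inverse of $E$.

For distinct $x,x'\in X$ choose an index $i=i(x,x')$ with $|x_i-x'_i|\ge\delta$, and put
\[
\lambda_x(z)=\prod_{x'\ne x}\frac{z_{i(x,x')}-x'_{i(x,x')}}{x_{i(x,x')}-x'_{i(x,x')}}.
\]
This polynomial has degree $q-1$, equals $1$ at $x$, and vanishes on the rest of $X$. Its coefficients in the variables $z/R$ have modulus at most $(2R/\delta)^{q-1}$.

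A standard basis vector of $\R^q$ corresponds to a function $e:X\to\C$ with $e(\bar x)=\overline{e(x)}$. It has at most two nonzero values, each of modulus $1$. The polynomial $\sum_xe(x)\lambda_x$ interpolates $e$. By the symmetry of $X$ and $e$, it still does so after we replace its coefficients by their real parts. Hence $EE'=I_q$ for a real matrix $E'$ whose entries have modulus at most $\beta:=(2R/\delta)^q$.

The Cauchy--Binet formula expresses $1=\det(EE')$ as a sum of at most $q^{Nq}$ products of $q\times q$ minors of $E$ and $E'$. Each minor of $E'$ has modulus at most $(q\beta)^q$. So some minor of $E$ has modulus at least $(q^{N+1}\beta)^{-q}$.

Condition on all coefficients of the series except the $q$ that belong to this minor. Those $q$ coefficients are uniformly distributed in $[-1,1]^q$. The event in the lemma confines their image under the corresponding submatrix of $E$ to a cube of side $2v/\kappa$. Its conditional probability is therefore at most
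\[
\bigl(v\,q^{N+1}\beta/\kappa\bigr)^q\le v^q(C/\delta)^{q^2}
\]
for a suitable $C=C(N,R,\kappa)$. \qed

\end{document}
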